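\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\head}[1]{\medskip\noindent{\bf #1~:}}
\newenvironment{pf}{\noindent{\bf Proof~:}}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Desingularization of minimal hypersurfaces\\ in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In dimension $3$, Scherk's singly periodic surfaces are used to remove the curves along which minimal surfaces cross. We prove a desingularization theorem in all higher dimensions, with no symmetry assumption. For each $n\geq 3$ there is an angle $\theta_n>0$ with the following property. Every nondegenerate closed minimal hypersurface of a Riemannian $(n+1)$-manifold, whose self-intersections are transverse double points with angle at most $\theta_n$, is a limit with multiplicity one of smooth embedded minimal hypersurfaces. The double locus, whose topology and geometry are arbitrary, is replaced by any sufficiently large number of catenoidal necks.
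\end{abstract}

\section{Introduction}

In Euclidean $3$-space, the union of two transverse planes is the limit of embedded minimal surfaces, namely of Scherk's singly periodic surfaces whose period tends to $0$. M. Traizet \cite{T1} and N. Kapouleas \cite{K1} turned this fact into a method for producing embedded minimal surfaces from immersed ones: a neighborhood of each double curve is replaced by a small bent Scherk surface. A general theorem of this kind in $3$-manifolds is announced, and its proof outlined, in \cite{K2}. It is also observed there that it is unclear how to extend the method to higher dimensions.

Models do exist in $\R^{n+1}$ for $n\geq 3$. F. Pacard \cite{P} constructed $(n-1)$-periodic minimal hypersurfaces which are asymptotic to two hyperplanes meeting at a small angle. They consist of two sheets joined by a lattice of catenoidal necks. J. Choe and J. Hoppe \cite{CH} found examples with angle $\pi/k$ over rectangular lattices. Three difficulties appear when one tries to use such models for gluing.

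\head{(i) - There is no lattice} A closed curve can be cut into equal intervals. The double locus of a hypersurface is an arbitrary closed $(n-1)$-manifold, which in general carries no periodic pattern, not even an approximate one.

\head{(ii) - There is no preferred model} In $\R^3$, Y. Bi \cite{Bi} has shown that a connected properly embedded minimal surface with the area growth of two planes is a catenoid or a Scherk surface. In higher dimensions the models already depend on a lattice, and by (i) one must also allow disordered arrangements of necks.

\head{(iii) - The interaction has long range} The equilibrium of one neck involves all the others. At a fixed angle, the ratio between the size of the necks and their spacing does not tend to $0$ when their number grows. Hence the errors made by treating necks as point charges do not disappear, and they accumulate over large distances.

\medskip

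We need some terminology. Let $\Sigma$ be a closed immersed minimal hypersurface of a smooth Riemannian manifold $(M^{n+1},g)$. It may be disconnected or one-sided. We say that $\Sigma$ has {\em simple crossings} if exactly two sheets pass through each multiple point, and if they are transverse. The double points then form a closed $(n-1)$-manifold $\Gamma$, along which the sheets make an angle $\theta:\Gamma\to(0,\pi/2]$. When $\theta<\pi/2$, we denote by $\Sigma^\#$ the closed manifold obtained by cutting $\Sigma$ along $\Gamma$ and joining the half sheets which make an obtuse angle. We say that $\Sigma$ is {\em nondegenerate} if each of its Jacobi fields is the normal part of a Killing field of $M$. This holds in particular when $0$ is the only Jacobi field, as is the case for generic metrics \cite{W}.

\begin{theorem}\label{th:1}
For each $n\geq 3$ there exists $\theta_n>0$, depending only on $n$, such that the following holds. Let $\Sigma$ be a nondegenerate closed minimal hypersurface of $(M^{n+1},g)$ with simple crossings, $\Gamma\neq\emptyset$ and $\theta\leq\theta_n$. Then, for every sufficiently large integer $N$, there is a smooth closed embedded minimal hypersurface $\Sigma_N$ of $(M,g)$ such that~:
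\begin{enumerate}
\item[(i)] As $N\to\infty$, $\Sigma_N$ converges to $\Sigma$ as a varifold. Away from $\Gamma$ the convergence is smooth and has multiplicity one.
\item[(ii)] $\Sigma_N$ is obtained from $\Sigma^\#$ by removing $2N$ balls and attaching $N$ tubes $[0,1]\times S^{n-1}$. Every component of $\Gamma$ carries some of these tubes, so that $\Sigma_N$ is connected if the image of $\Sigma$ is.
\item[(iii)] Each tube is a perturbation of a piece of an $n$-catenoid whose size is comparable to $N^{-1/(n-1)}$.
\end{enumerate}
\end{theorem}

To our knowledge, this is the first desingularization theorem for general minimal hypersurfaces of dimension $n\geq3$. The pair $(M,\Sigma)$ is fixed while $N\to\infty$. The threshold $\theta_n$ does not depend on curvature bounds, on the spectrum of the Jacobi operator, or on the ratio $\max\theta/\min\theta$. It is obtained by compactness arguments and is not explicit. We do not know whether the result holds for all angles, and we do not treat triple points.

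Any flat torus contains two subtori of codimension $1$ which meet at an arbitrarily small angle, and their union is nondegenerate. This gives the~:

\begin{corollary}
Every flat torus of dimension at least $4$ contains closed connected embedded minimal hypersurfaces of uniformly bounded area, whose first Betti numbers take all sufficiently large values.
\end{corollary}

The proof of Theorem~\ref{th:1} also applies to the union of an $n$-catenoid and of hyperplanes orthogonal to its axis. We obtain a counterpart of the construction of \cite{K1}.

\begin{theorem}\label{th:2}
Let $n\geq3$ and $k\geq3$. For every sufficiently large $j$, there is a complete properly embedded minimal hypersurface of $\R^{n+1}$, with finite total curvature and $k$ hyperplanar ends, which is diffeomorphic to the connected sum of $j$ copies of $S^1\times S^{n-1}$ with $k$ points removed.
\end{theorem}

Immersed examples with any number of ends are due to S. Fakhi and F. Pacard \cite{FP}. Embedded examples with arbitrarily many ends have been constructed, by other methods, by A. Coutant \cite{Co} and by S. Aryan and A. McWeeney \cite{AM}.

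\medskip

The proof goes as follows. We prescribe the positions $Y\subset\Gamma$ of the necks, asking only that they be neither too close nor too sparse, and we pay for this with Lagrange multipliers. In \S3 and \S4 we solve this constrained problem exactly in the normal bundle of $\Gamma$, where two reflections are available. This is where the angle has to be small. The constraints are invariant under translations normal to $\Gamma$. These translations provide Jacobi fields with a sign, from which we derive in \S5 a Liouville theorem valid for every $Y$. The solution can then be transplanted into $M$. In \S6 we {\em maximize} the area with respect to $Y$ and show that the maximum is interior, so that the multipliers vanish. Killing fields and ends are dealt with in \S7.

\medskip

Several ideas are borrowed. The picture of a Scherk hypersurface as two sheets joined by necks, and the matching of Cauchy data, come from \cite{P}; see also \cite{T2}. In doubling constructions for surfaces \cite{KM}, A. Chu and D. Stern \cite{CS} have identified the balancing conditions with the gradient of a Coulomb energy, whose critical points they find variationally. Our separation argument adapts an argument of E. Lieb for Coulomb gases, see \cite{PS}. The limit equation of \S4 contains a capacity term of the kind found in \cite{CM}, and the blow-up argument of \S5 follows the scheme of \cite{Si}.

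\section{Definitions and notations}

We set $d:=n-1$ and fix $\gamma\in(0,1)$. Until \S7, we assume that $\Sigma$ has no nonzero Jacobi field.

\head{Coordinates near $\Gamma$} At $y\in\Gamma$, the two sheets determine two lines in the plane normal to $\Gamma$. Let $x$ and $z$ be the coordinates of this plane along the bisectors of the acute and of the obtuse angles. They are defined up to sign, and our constructions do not depend on the choice of signs. An object is called {\em symmetric} if it is invariant under both $x\to-x$ and $z\to-z$. A vector is called {\em transverse} if it is a combination of $\del_x$ and $\del_z$.

Put $t:=\tan(\theta/2)$. In Fermi coordinates the sheets are $z=\pm tx+x^2k_\pm(y,x)$. We compose these coordinates with the map $z\mapsto z+\frac12x^2(k_++k_-)+\frac1{2t}xz(k_+-k_-)$. In the new coordinates
\[
\Sigma=\{z=\pm t(y)\,x\},
\]
and $g$ agrees along $\Gamma$ with the product metric $g_0:=g_\Gamma+dx^2+dz^2$.

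\head{The $n$-catenoid} We write $\cM u:=\dv\big(\nabla u/\sqrt{1+|\nabla u|^2}\big)$, and call {\em flux} the normal component of $\nabla u/\sqrt{1+|\nabla u|^2}$. Let $\cC_h$ be the vertical $n$-catenoid asymptotic to $z=\pm h$. Its upper end is the graph of a radial function $h+O(r^{2-n})$, whose total flux is $q_0h^d$ for a constant $q_0=q_0(n)>0$. The only Jacobi fields of $\cC_h$ which tend to $0$ at both ends are those of the horizontal translations; see \cite{FP} or \cite[\S3.3]{P}.

\head{The scales} Define $\tau$ by $N=\tau^{-d}\int_\Gamma 2t/q_0$. {\em From now on, all lengths are multiplied by $\tau^{-1}$.} The necks will then have size of order $1$. We define three functions on $\Gamma$ by
\[
\ell:=(q_0/2t)^{1/d},\qquad m:=\ell^{2-n},\qquad L:=\ell^d ,
\]
so that $t\ell=q_0m/2$ and $\ell/L=m$. The function $\ell$ is the spacing of the necks, and it is large when $\theta$ is small. Let $\hat d$ and $\mu$ be the distance and the volume of the metric $\ell^{-2}g_\Gamma$. Then $\mu(\Gamma)=N$. We also set
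\[
\kappa:=\frac1{10n},\qquad \alpha:=1-\kappa,\qquad X:=\tau^{-1+\kappa},\qquad r_*:=\tau^{-1+4\kappa},
\]
and $P:=\{z=0,\ |x|\leq X\}$, with the metric induced by $g_0$. As $N\to\infty$, balls of radius $O(X)$ become Euclidean after rescaling, and the oscillation of $t$ on them tends to $0$.

\head{Configurations} Two constants $\delta<1/10$ and $R>10$ will be fixed later. A {\em configuration} is a finite set $Y\subset\Gamma$ whose points are at mutual $\hat d$-distance $>\delta/4$, and such that $\hat d(\cdot,Y)<4R$ on $\Gamma$. For $y\in Y$, let $B_y\subset P$ be the ball of center $y$ and radius $r_y:=\delta\ell(y)/10$. These balls are disjoint. Let $\sigma_y$ be the uniform probability measure on $\del B_y$, and let
\[
G_y:=\frac{\max(\dist(\cdot,y),r_y)^{2-n}}{(n-2)\,|S^{n-1}|}.
\]
In the Euclidean case $-\Delta G_y=\sigma_y$.

\head{The constraints} Fix a smooth even function $\Psi\geq0$ with support in $[-\frac12,\frac12]$ and $\Psi(0)>0$. If $S$ is a hypersurface which contains a nearly vertical catenoidal neck $S_y$, we put
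\[
b_y(S):=\int_{S_y}\Psi(\nu_z)\,\exp_y^{-1}(y')\,dA(y',x,z)\ \in T_y\Gamma .
\]
Here the unit normal $\nu$ and $dA$ are computed for $g_0$. The integrand is supported near the waist of the neck, and the equation $b_y=0$ says that the waist is centered above $y$. It will be essential that {\em $b_y$ is invariant under transverse translations}.

\head{Order of the constants} We choose first $\delta=\delta(n)$, then $R=R(n,\delta)$, then $\theta_n$, and finally $N$, which may depend on $\Sigma$. Constants $c_n,C_n$ depend only on $n$, and $C_\delta$ only on $n$ and $\delta$. Constants $C$ depend on $n,\delta,R$, except in \S5 and \S7 where they may also depend on $\Sigma$.

A quantity is $o(1)$ if, for each $\eta>0$, it is smaller than $\eta$ in absolute value as soon as $\max\theta\leq\theta_0(n,\delta,R,\eta)$ and $N\geq N_0(\Sigma,\eta)$. All statements are made for $\theta$ small and $N$ large in this sense. Thus an error which tends to $0$ as $N\to\infty$, with $\Sigma$ fixed, is $o(m)$. When we argue by contradiction along a sequence with $\max\theta\to0$, we may take $N$ as large as we please for each term.

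\section{Necks close to a truncated $n$-catenoid}

Let $B\subset\R^d\times\R$ be the ball of center $0$ and radius $r$, and $\sigma$ the uniform probability measure on $\del B$. Norms on $\del B$ are computed after rescaling to the unit sphere, and $\bar\varphi$ is the mean of $\varphi$. If $\varphi$ is bounded in $C^{2,\gamma}$ and $r$ is large, the solution $U_\varphi$ of $\cM U=0$ with boundary values $\varphi$ differs from the harmonic extension by $O(r^{-2})$ in the rescaled norm. The same holds for its derivative with respect to $\varphi$.

\begin{proposition}\label{pr:neck}
Fix $K'>1$ and let $r$ be large. For each $\varphi$ which is even in $x$ and satisfies $\|\varphi\|_{2,\gamma}<K'$ and $\bar\varphi>1/K'$, there exist $\lambda\in\R^d$ and a symmetric hypersurface $\cC(\varphi)\subset B\times\R$, bounded by the graphs of $\pm\varphi$, such that~:
\begin{enumerate}
\item[(i)] $\cC(\varphi)$ satisfies $b_0=0$ and is critical for ${\rm Area}-\lambda\cdot b_0$. The linearization of this system, on symmetric variations fixing the boundary, is invertible. The solution depends smoothly on $\varphi$.
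\item[(ii)] $\lambda=O(1/r)$. The upper half of $\cC(\varphi)$ is a graph, and on compact sets $\cC(\varphi)$ is $O(1/r)$-close to $\cC_{\bar\varphi}$.
\item[(iii)] Let $\cQ(\varphi)$ be the measure on $\del B$ whose density is the flux of this graph minus the flux of $U_\varphi$. Then
\begin{equation}\label{eq:Q}
\cQ(\varphi)=\big(q_0\bar\varphi^{\,d}+\mathcal R(\varphi)\big)\,\sigma,
\end{equation}
where $\mathcal R:C^{2,\gamma}\to C^{1,\gamma}$ and its derivative are $O(1/r)$.
\end{enumerate}
\end{proposition}
\begin{pf}
Write $U=U_\varphi$. Choose $h=\bar\varphi+O(1/r)$ so that $\cC_h$ has height $U(0)$ above $\del B$. Let $\mathbf n$ be a symmetric vector field along $\cC_h$, nowhere tangent, and equal to $\pm\del_z$ on the ends. We displace $\cC_h$ by $(U-U(0)+w)\,\mathbf n$, where $w$ is symmetric and vanishes on the boundary. Let $\rho$ be the distance to the axis of $\cC_h$. We measure $w$ by the scale invariant $C^{2,\gamma}$ norm of $\rho^{n-2}w$, and the Euler-Lagrange expression $F$ by the scale invariant $C^{0,\gamma}$ norm of $\rho^{n+1}F$.

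We first show that the linearized system at the truncated catenoid, with unknowns $(w,\dot\lambda)$, has a uniformly bounded inverse. It has index $0$, so an a priori estimate is enough. On the ends the operator has no term of order $0$, and $\rho^{2-n}-\rho^{1-n}$ is a barrier because its Laplacian is $-(n-1)\rho^{-n-1}$. Hence, if the estimate failed as $r\to\infty$, we would obtain a nonzero solution of the homogeneous system on a complete catenoid, with $w=O(\rho^{2-n})$. A translation by $v\in\R^d$ changes $b_0$ by $(\int\Psi(\nu_z))\,v$. Integrating the equation against the Jacobi fields of these translations therefore gives $\dot\lambda=0$. So $w$ comes from a horizontal translation. This translation is along $\R^d$ by symmetry, and it vanishes by the linearized constraint. This is a contradiction.

The nonlinear part of $\cM u$ is of the form $O(|\nabla u|^2)\nabla^2u$. Both $U$ and the profile of $\cC_h$ solve $\cM u=0$, and their derivatives of order $j\geq1$ are $O(r^{-j})$ and $O(\rho^{2-n-j})$ respectively. So only cross terms remain at $(w,\lambda)=(0,0)$, and they are $O(r^{-1}\rho^{-n-1})$. On compact sets $U-U(0)=O(1/r)$. Thus the error is $O(1/r)$ in our norms. In the same way, the linearization differs from that of the catenoid by $O(1/r)$, and the second derivatives with respect to $(w,\lambda)$ are bounded.

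The contraction principle gives a solution $(w,\lambda)=O(1/r)$, with invertible linearization. Identify the catenoids $\cC_h$ by diffeomorphisms which are vertical on the ends. The derivative of the error with respect to $\varphi$ is then also $O(1/r)$, and hence so is that of $(w,\lambda)$. On $\del B$, the difference of the two fluxes is the flux of $\cC_h$ up to $O(r^{-n})$. This proves (\ref{eq:Q}).
\end{pf}

We define $W(\varphi):=\frac12{\rm Area}(\cC(\varphi))-{\rm Area}({\rm graph}\,U_\varphi)$. Since the constraint is preserved when $\varphi$ varies, the first variation formula gives $DW(\varphi)\psi=\int\psi\,\cQ(\varphi)$. When $\varphi$ is a constant $h$, the neck is a catenoid and $\cQ(h)$ is a multiple of $\sigma$. We then write $W_r(h)$ for $W$. Integrating $DW$, first along catenoids starting from $h=0$ and then from $\bar\varphi$ to $\varphi$, we get
\begin{equation}\label{eq:W}
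\begin{gathered}
W_r(h)=\frac{q_0}{n}h^n+O(1/r),\qquad W_r'(h)=q_0h^d+O(1/r),\\
W(\varphi)=W_r(\bar\varphi)+O\big(r^{-1}\|\varphi-\bar\varphi\|_{2,\gamma}^2\big).
\end{gathered}
\end{equation}

The construction is stable under small perturbations of the metric of $B$ which are even in $x$. It therefore applies to the balls $B_y$, with additional errors which tend to $0$ as $N\to\infty$. For a function $u$ on $P$, we write $\cQ_y(u)$ and $W_y(u)$ for the quantities associated with $\varphi=u|_{\del B_y}$.

\section{Symmetric hypersurfaces with many necks}

\subsection{The model equation}

In this section all functions on $P$ are even in $x$. Let $\zeta$ be a smooth even convex function equal to $|x|$ for $|x|\geq1$. Let $\chi$ be an even cutoff function, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. We set
\[
u_0:=1+t\ell\,\zeta(x/\ell),\qquad f:=\chi(x/\ell)\,\cM u_0,\qquad \omega:=\cM u_0-f .
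\]
The function $f$ only compensates for the variation of $t$. For fixed $\Sigma$ it is $O(\tau^2|x|)$. The function $\omega$ is $O(\ell^{-n})$ and is supported in the {\em layer} $\{|x|\leq2\ell\}$. It satisfies $\int\omega\,dx=(q_0+o(1))\ell^{-d}$.

Given a configuration $Y$, we consider the problem
\begin{equation}\label{eq:model}
\cM u=f+\sum_{y\in Y}s_y\,\cQ_y(u)\quad\mbox{in }P,\qquad u=u_0\quad\mbox{on }\del P .
\end{equation}
The weights $s_y$ are equal to $1$, except possibly for one of them, which belongs to $[0,1]$. This is the Euler-Lagrange equation of
\[
\mathcal E(u):=\int_P\Big(\sqrt{1+|\nabla u|^2}+f\,(u-u_0)\Big)+\sum_ys_yW_y(u).
\]
To solve it we use, for $\varsigma\in[0,1]$ and $\omega':=\ell^{-n}(1-\chi(x/\ell))$, the family of equations
\begin{equation}\label{eq:hom}
\cM u=f+\varsigma\sum_ys_y\cQ_y(u)+(1-\varsigma)\big(\omega+\omega'(u-u_0)\big).
\end{equation}

We work with continuous functions which are $C^{2,\gamma}$ up to the spheres $\del B_y$ from both sides. We denote by $\|\cdot\|$ the corresponding scale invariant norm, in which derivatives of order $j$ are multiplied by $(\ell+|x|)^j$. We write $v:=u-u_0+1$, and let $\cU$ be the convex set of functions $u$, equal to $u_0$ on $\del P$, such that
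\[
\Lambda^{-1}\leq v\leq\Lambda,\qquad\|v\|\leq K .
\]
The constants $\Lambda$ and $K$ will depend only on $n,\delta,R$. In the layer, $u-v=O(m)$.

\subsection{Linear analysis}

For $u\in\cU$, the linearization of $\cM$ has the form $\dv(A\nabla\,\cdot)$, and $\cM u-\cM u_0$ has the form $\dv(A\nabla v)$. In both cases $A={\rm Id}+o(1)$ in the piecewise scale invariant $C^{1,\gamma}$ norm. We use three standard facts about the equation $\dv(A\nabla\phi)=F$, see \cite{GT}, \cite{LU}.

\head{(S)} The Schauder estimate for transmission problems bounds $\|\phi\|$ by $C\sup|\phi|$ plus a constant times the scale invariant norm of $F$. It also holds locally. In this norm $\omega$, $\omega'$, $\cQ_y$ and $D\cQ_y$ are $O(m)$, so that terms $D\cQ_y\,\phi$ can be absorbed.

\head{(H)} If $\phi$ is bounded and $F$ is a measure with mass at most $CL^{-1}r^{n-1}$ on balls of radius $r$, then $\phi(L\,\cdot)$ is locally bounded in $C^{1/2}\cap H^1$. This is Morrey's estimate, obtained by comparison with harmonic functions.

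\head{(PL)} A bounded subsolution in a Euclidean half-space does not exceed the supremum of its boundary values.

\medskip

Consider a sequence of problems with $\max\theta\to0$, and divide lengths by $L$ around a point of $\Gamma$. Since $\ell/L\to0$, the measures $\sum s_y\sigma_y$, regarded as right hand sides, subconverge to $\varrho(y)\,\delta_{\{x=0\}}$. By the definition of a configuration, $C^{-1}\leq\varrho\leq C$, where $C$ does not depend on $\Lambda$ or $K$. Likewise $\omega$ and $\omega'$ converge to $q_0\delta_{\{x=0\}}$ and $q_1\delta_{\{x=0\}}$, where $q_1:=\int(1-\chi)>0$.

\begin{lemma}\label{le:lin}
Let $\cL$ be the linearization of (\ref{eq:hom}) at a function of $\cU$, or an average of such linearizations.
\begin{enumerate}
\item[(i)] Consider a sequence of problems with $\max\theta\to0$, and solutions of $\cL\phi=\sum_yk_y\sigma_y$ which vanish on $\del P$. Assume that $\|k_y\|_{1,\gamma}\leq C$ and that, for each $\eta>0$, the number of $y$ with $\|k_y\|_{1,\gamma}>\eta$ stays bounded. Then $\sup|\phi|\to0$.
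\item[(ii)] The operator $\cL$, with Dirichlet conditions, is invertible. In the flat case, where $P=\R^n$, $t$ is constant and $Y$ is infinite, $\cL$ has no bounded kernel.
\end{enumerate}
\end{lemma}
\begin{pf}
If (i) fails, we may normalize so that $\sup\phi=\sup|\phi|=1$, and the assumptions on $k_y$ still hold. By (S), $\|\phi\|\leq C$. By the maximum principle, the supremum is attained in the layer. We rescale by $L$ there. By (H) and (\ref{eq:Q}), a subsequence converges locally uniformly to a solution of
\[
\Delta\phi=\beta(y)\,\phi\,\delta_{\{x=0\}},\qquad\beta\geq C^{-1},\qquad\phi(0)=1=\sup\phi .
\]
The terms $k_y\sigma_y$ disappear because the mass of each sphere tends to $0$. Near $0$ the function $\phi$ is subharmonic, hence constant. This contradicts the equation.

Taking $k_y=0$ shows that $\cL$ is injective. In the flat case we use (PL) and a point of the layer where the supremum is almost attained. Finally, (S) holds uniformly when the terms $D\cQ_y$ are multiplied by a number in $[0,1]$, so that $\cL$ has index $0$.
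\end{pf}

\subsection{The nonlinear problem}

\begin{proposition}\label{pr:model}
For suitable $\Lambda$ and $K$, the problem (\ref{eq:model}) has a unique solution in $\cU$. It depends smoothly on the weights.
\end{proposition}
\begin{pf}
Choose $\Lambda>2$ such that $\varrho\,(\Lambda/2)^d\geq2$ and $\varrho\,(2/\Lambda)^d\leq1/2$ for all limit densities $\varrho$. We claim that every solution of (\ref{eq:hom}) in $\cU$ satisfies $2/\Lambda\leq v\leq\Lambda/2$. Otherwise, we rescale by $L$ at a point of the layer where $v$ is extremal. By (H) we obtain in the limit a solution of
\[
\Delta v=\big(\varsigma q_0(\varrho v^d-1)+(1-\varsigma)q_1(v-1)\big)\,\delta_{\{x=0\}} ,
\]
which has at $0$ either a maximum $\geq\Lambda/2$ or a minimum $\leq2/\Lambda$. Near $0$, the coefficient of $\delta_{\{x=0\}}$ is positive in the first case and negative in the second. Both cases are impossible. Now (S) gives $\|v\|\leq C\Lambda+o(1)$ with $C$ independent of $K$, and we take $K=4C\Lambda$.

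Hence solutions stay in the interior of $\cU$. For $\varsigma=0$, $u_0$ is a solution. The set of $\varsigma$ for which a solution exists is open by Lemma~\ref{le:lin}. It is closed by Ascoli's theorem and by (S) applied to differences of solutions. The difference of two solutions of the same equation is annihilated by an averaged linearization, and this gives uniqueness.
\end{pf}

\head{The model hypersurface} Let $u_Y$ be the solution when all weights are $1$, and put $E_0(Y):=2\mathcal E(u_Y)$. We define $S_{\rm mod}(Y)$ to be the union of the graphs of $\pm u_Y$ over $P\setminus\bigcup B_y$ and of the necks $\cC(u_Y|_{\del B_y})$. Inside $B_y$ the function $u_Y$ coincides with $U_\varphi$. So (\ref{eq:model}) says that the flux of the neck equals the exterior flux of $u_Y$. Therefore $S_{\rm mod}(Y)$ is $C^1$, and hence smooth. It satisfies $b_y=0$ for all $y$, and it is critical for
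\[
{\rm Area}_{g_0}+2\int_Pf\,(u-u_0)-\sum_y\lambda_y^0\cdot b_y ,
\]
for some small multipliers $\lambda^0_y$. The critical value is $E_0(Y)$.

Consider a symmetric solution of the linearization of this system. By Proposition~\ref{pr:neck}(i), above $B_y$ it is a derivative of $\cC(\varphi)$ with respect to $\varphi$. Outside the balls it gives a variation of $u_Y$, which we continue inside by the derivative of $U_\varphi$. The resulting function is in the kernel of $\cL$. So the system is nondegenerate among symmetric variations. By the implicit function theorem and uniqueness, $S_{\rm mod}(Y)$ and $\lambda^0$ depend smoothly on $Y$.

\head{Flat models} Fix $\Sigma$ and let $N\to\infty$. By elliptic regularity, the hypersurfaces $S_{\rm mod}(Y)$, seen from points of $\Gamma$, subconverge smoothly to hypersurfaces of $\R^{n+1}$. We call the limits {\em flat models}. They form a compact family, which is invariant under translations along $\R^d$. Each of them is described by a solution $u$ of (\ref{eq:model}) in $\R^n$, with $t$ constant and $f=0$, which satisfies the bounds defining $\cU$. Since $\cQ_y\geq0$, (PL) gives
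\begin{equation}\label{eq:PL}
u\leq\sup_{\{x=0\}}u+t|x|\qquad\mbox{in a flat model}.
\end{equation}

\subsection{The effect of one neck}

We now estimate the influence of a single neck, which is of order $m$. We write $q_y:=s_yq_0u(y)^d$.

\begin{lemma}\label{le:fine}
\begin{enumerate}
\item[(i)] Fix $T>0$. On a ball of radius $T\ell$ centered on $\Gamma$, the function $u+\sum q_yG_y$ differs from a harmonic function by $o(m)$. The sum is over those $y$ for which $B_y$ meets the ball. The same holds in flat models.
\item[(ii)] If $Z$ and $Z\cup\{p\}$ are configurations and $p\notin Z$, then, with $m=m(p)$ and $h=u_Z(p)$,
\[
\sup_P\big|u_{Z\cup\{p\}}-u_Z+q_0h^dG_p\big|=o(m),\qquad
E_0(Z\cup\{p\})-E_0(Z)=\Phi_{\ell(p)}(h)+o(m).
\]
The function $\Phi_\ell$ is independent of $Z$ and is continuous in $\ell$. It satisfies $\Phi_\ell(h)=\frac2nq_0h^n+o(1)$ and $\Phi'_\ell(h)=2q_0h^d+o(1)$.
\item[(iii)] If $\Omega$ is a ball of radius $r_*$ in $\Gamma$, or if $\Omega=\Gamma$, then
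$\sum_{y\in Y\cap\Omega}u_Y(y)^d=(1+o(1))\,\mu(\Omega)$.
\end{enumerate}
\end{lemma}
\begin{pf}
(i) By (H), the oscillation of $v$ on a ball of radius $2T\ell$ is $O((\ell/L)^{1/2})=O(m^{1/2})$. By (S),
\begin{equation}\label{eq:osc}
\ell\,|\nabla u|=O(m^{1/2}),\qquad\|u-\bar u\|_{C^{2,\gamma}(\del B_y)}=O(m^{1/2}).
\end{equation}
We have $\Delta u-\cM u=\dv O(|\nabla u|^3)$, and this term contributes $O(\ell^{-2}m^{3/2})$ to $u$. By (\ref{eq:Q}), $s_y\cQ_y=(q_y+o(1))\sigma_y$. The potential of $\sigma_y$ is $O(m)$, and the claim follows.

(ii) Let $u_s$ be the solution for $Z\cup\{p\}$ with weight $s_p=s$. For $s=0$ it is $u_Z$, and $\cL\,\del_su_s=\cQ_p(u_s)$. Let $\mathcal G$ be the solution of $\dv(A\nabla\mathcal G)=\cQ_p(u_s)$ which vanishes on $\del P$, where $\dv(A\nabla\,\cdot)$ is the principal part of $\cL$.

The strip $P$ has width $2X$ and is almost Euclidean at scale $X$. Hence the Euclidean Sobolev inequality holds, with a constant $C_n$, for functions which vanish on $\del P$. The Green function is therefore bounded by $C_n\dist^{2-n}$ \cite{Da}, and
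\[
|\mathcal G|\leq Cm\,(1+\dist(\cdot,p)/\ell(p))^{2-n}.
\]
Rescaling by $\ell(p)$ and passing to the limit, this bound and Liouville's theorem give $\mathcal G=-q_0u_s(p)^dG_p+o(m)$ uniformly on $P$. Next,
\[
\cL\Big(\frac{\del_su_s-\mathcal G}{m}\Big)=\sum_ys_y\,D\cQ_y\Big(\frac{\mathcal G}m\Big),
\]
and by (S) and the decay of $\mathcal G$, Lemma~\ref{le:lin}(i) applies. Thus $\del_su_s=\mathcal G+o(m)$, so that $u_s=u_Z-sq_0h^dG_p+o(m)$. This gives the first estimate.

Since $u_s$ is critical, $E_0(Z\cup\{p\})-E_0(Z)=2\int_0^1W_p(u_s)\,ds$. By (i), the mean of $u_Z$ on $\del B_p$ is $h+o(m)$. Using (\ref{eq:W}) and (\ref{eq:osc}), we obtain the second estimate with
\[
\Phi_\ell(h):=2\int_0^1W_{r_p}\big(h-sq_0h^dG_p(p)\big)\,ds .
\]

(iii) We test the equation $\dv(A\nabla v)=\sum\cQ_y-\omega$ with the product of $1-\chi(x/r_*)$ and of the characteristic function of $\Omega$, smoothed at scale $r_*^{1/2}$. Since $|\nabla v|\leq K/(\ell+|x|)$, the left hand side contributes $O({\rm vol}(\Omega)\,r_*^{-1}\log r_*)$. As $N\to\infty$, this is negligible compared to $\mu(\Omega)$, and so is the effect of the smoothing.
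\end{pf}

The next lemma says that $u_Y$ cannot be maximal close to a neck. It fixes the value of $\delta$.

\begin{lemma}\label{le:dip}
The following holds if $\delta$ is small enough, depending only on $n$. Let $y_0\in\Gamma$ satisfy $u_Y(y_0)\geq1/4$ and $\hat d(y_0,Y)\leq2\delta$. Then there is $p\in\Gamma$ such that
\[
\dist(p,y_0)\leq r_*,\qquad\hat d(p,Y)>2\delta,\qquad u_Y(p)\geq u_Y(y_0)+m(y_0).
\]
\end{lemma}
\begin{pf}
We first show that the last inequality holds at some point of $\Gamma$ within distance $r_*^{1/2}$ of $y_0$. If this fails for arbitrarily large $N$, then (\ref{eq:PL}) gives a flat model in which $u\leq u(y_0)+m+t|x|$. We apply Lemma~\ref{le:fine}(i) and the mean value formula on the ball of center $y_0$ and radius $\ell$. All the functions $G_y$ are superharmonic. For one of them, $|y-y_0|\leq2\delta\ell$ and $q_y\geq5^{-d}q_0$. Hence
\[
u(y_0)\leq u(y_0)+m+t\ell-c_n\big((2\delta)^{2-n}-1\big)m+o(m).
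\]
Since $t\ell=q_0m/2$, this is false for small $\delta$.

We repeat this step as long as the new point is within $\hat d$-distance $2\delta$ of $Y$. As $u_Y$ is bounded on $\Gamma$, the number of steps is bounded independently of $N$.
\end{pf}

\section{The gluing procedure}

In this section $\Sigma$ is fixed and $N\to\infty$. Constants do not depend on $N$ or on $Y$. We write $\rho:=1+\dist(\cdot,\Gamma)$, so that $\rho\leq C/\tau$ near $\Sigma$. H\"older norms are scale invariant at scale $\rho$.

\subsection{Jacobi fields of the flat models}

A flat model $S$ is critical for ${\rm Area}-\sum\lambda^0_y\cdot b_y$. This is a parametric integral, and it is elliptic because the multipliers are small. Its Jacobi operator $\cJ$ is the sum of a uniformly elliptic operator $\dv(A\nabla\,\cdot)$ and of a potential. By invariance under transverse translations,
\[
\cJ\nu_x=\cJ\nu_z=0 .
\]
We orient $S$ so that $\nu_z>0$ where $z>0$. We claim that $\nu_x<0$ where $x>0$. On a large fixed compact part of each neck, this follows from symmetry and from closeness to the catenoid. The rest of the upper half of $S$ is a minimal graph. The $x$-derivative of its height is bounded and solves an equation with no term of order $0$. It is nonnegative on the boundary of the part where $x>0$, so it is positive by (PL) and the strong maximum principle. This proves the claim.

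\begin{proposition}\label{pr:liou}
Let $\phi$ and $(\dot\lambda_y)$ solve, on a flat model,
\[
\cJ\phi=\sum_y\dot\lambda_y\cdot\nabla b_y,\qquad Db_y(\phi)=0\quad\mbox{for all }y .
\]
Assume that $|\phi(p)|\leq C(1+|p|)^\alpha$, and that the symmetric part of $\phi$ is $O(\rho^\alpha)$. Then $\dot\lambda=0$, and $\phi=a\cdot\nu$ for a constant transverse vector $a$.
\end{proposition}
\begin{pf}
{\em The symmetric part.} The functions $\nabla b_y$ are symmetric, so the symmetric part of $\phi$ solves the same system. As in \S4.3, it defines a solution $\dot u$ of $\cL\dot u=0$. On $\{x>\ell\}$, rotations of the $(x,z)$-plane provide the solution $x+u\,\del_xu\geq x$ of the linearized equation. Since $\dot u=O(\rho^\alpha)$, the maximum principle gives $|\dot u|\leq C+\eta\,(x+u\,\del_xu)$ for every $\eta>0$. So $\dot u$ is bounded, and it vanishes by Lemma~\ref{le:lin}(ii). By Proposition~\ref{pr:neck}(i), the symmetric part of $\phi$ and $\dot\lambda$ vanish.

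{\em The odd parts.} It remains to treat a solution of $\cJ\phi=0$ which is odd in $x$ or in $z$. Let $w$ be $-\nu_x$ or $\nu_z$ accordingly, and let $S^+:=\{w>0\}$. This half of $S$ has two wings, each of which is asymptotic to a half-hyperplane up to a bounded distance. On both wings, $w$ tends uniformly to the same positive constant. By the Hopf lemma and the compactness of the family of flat models, $w$ is comparable to $\min(1,\dist(\cdot,\del S^+))$. The quotient $\eta:=\phi/w$ is smooth and satisfies
\[
\dv(w^2A\nabla\eta)=0\quad\mbox{in }S^+ .
\]
No boundary terms appear in integrations by parts, because $w=0$ on $\del S^+$. We have to show that $\eta$ is constant.

Suppose that it is not, and set $I(r):=\inf_cr^{-n}\int_{S^+\cap\{|p|<r\}}w^2(\eta-c)^2$. Fix $\alpha'\in(\alpha,1)$. Since $I(r)\leq Cr^{2\alpha}$ for large $r$, there are $r_j\to\infty$ such that $0<I(Tr_j)\leq T^{2\alpha'}I(r_j)$ for all $T\geq1$. Let $\eta_j:=I(r_j)^{-1/2}(\eta(r_j\,\cdot)-c_j)$, where $c_j$ is the optimal constant at radius $r_j$. By Caccioppoli's inequality, these functions have locally bounded weighted $H^1$ norm.

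Before rescaling, the part of $S^+$ where $|x|\leq3\ell$ is covered, with bounded overlap, by connected pieces of bounded size, each of which meets both wings. When $w=-\nu_x$, this is because there is a neck within distance $4R\ell$ of every point of $\R^d$. On these pieces the Poincar\'e inequality with weight $w^2$ holds uniformly. We sum these inequalities and rescale. It follows that, locally, the weighted $L^2$ norm of $\eta_j$ in the layer tends to $0$, and so does the $L^2$ norm of the difference between its traces on the two wings.

Hence a subsequence converges, strongly in $L^2_{\rm loc}$ and weakly in $H^1_{\rm loc}$, to a function on the union of two half-hyperplanes, with equal traces on their common boundary. We unfold this union onto $\R^n$. The volume of the layer tends to $0$, so the layer does not contribute to the weak formulation of the equation. Therefore the limit is harmonic in $\R^n$. It is not constant, and it grows at most like $r^{\alpha'}$ in mean square. This is impossible.
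\end{pf}

\subsection{The approximate solution}

Let $\ell_*:=4\max\ell$ and $\psi:=u_Y-t|x|$. For $\ell_*\leq|x|\leq X/2$ we have $\cM(t|x|+\psi)=\cM(t|x|)$ and $|\nabla^j\psi|\leq C\rho^{-j}$. We cut off $\psi$ between $|x|=X/4$ and $|x|=X/2$, and continue by $\Sigma$. This turns $S_{\rm mod}(Y)$ into a closed embedded hypersurface $S_0$ of $M$.

We fix, before rescaling, an auxiliary metric on $M$ which is equal to $g_0$ near $\Gamma$ and to $g$ outside a tubular neighborhood of $\Gamma$. We use it to define normals, covariant derivatives and the exponential map. For a vector field $V$ along $S_0$, let $S_V$ be the image of $\exp V$. Let $\cH(V,\lambda)$ be the Euler-Lagrange expression at $S_V$ of
\[
\mathcal A_\lambda:={\rm Area}_g-\sum_y\lambda_y\cdot b_y .
\]
We want to solve the system
\begin{equation}\label{eq:sys}
\cH(V,\lambda)=0,\qquad b_y(S_V)=0\quad\mbox{for all }y\in Y .
\end{equation}
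The error $e:=\cH(0,\lambda^0)$ satisfies
\begin{equation}\label{eq:err}
|\nabla^je|\leq C\tau^{1-\kappa}\rho^{-1-j}.
\end{equation}
Indeed, $g-g_0=O(\tau\rho)$ and its derivatives of order $j\geq1$ are $O(\tau^j)$. So $e=O(\tau)$ for $|x|\leq\ell_*$. On the wings, the graph of $t|x|$ is minimal for $g$, and adding $\psi$ does not change its mean curvature for $g_0$. So adding $\psi$ changes its mean curvature for $g$ by $O(\tau\rho|\nabla^2\psi|+\tau|\nabla\psi|+\tau^2|\psi|)=O(\tau/\rho)$. The cutoff creates an error $O(X^{-2})$. Derivatives are estimated in the same way.

\head{The deformations} The correction may move the necks by much more than their size, so we cannot use normal graphs. Let $\phi\,\nu$ be a normal field on $S_0$. For a point $p=(y,x,z)$ of $S_0$ in the tubular neighborhood, consider the four points of $S_0$ whose first two coordinates are $y$ and $\pm\sqrt{x^2+\ell_*^2}$. Let $\mathbf a(p)$ be the transverse vector $a$ which minimizes the sum of $(\phi-a\cdot\nu)^2$ over these points. This problem is uniformly nondegenerate, since the sheets of $\Sigma$ are transverse. We set
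\[
\Pi\phi:=\chi_0\,\mathbf a+(\phi-\chi_0\,\mathbf a\cdot\nu)\,\nu ,
\]
where $\chi_0$ is a cutoff function, fixed before rescaling, which is equal to $1$ near $\Gamma$. Then $\Pi\phi\cdot\nu=\phi$. Moreover, near $\Gamma$, $\Pi(a\cdot\nu)=a$ for every constant transverse vector $a$.

We only use fields $V$ in the range of $\Pi$. We measure them with the norm
\[
\|V\|_*:=\tau^\alpha\sup|V|+\sup_{y\in\Gamma,\ \ell_*\leq r\leq c/\tau}\Big(r^{-\alpha}\inf_a\sup_{S_0\cap B(y,r)}|V-a|\Big)+\|\rho^\kappa\nabla V\|_{1,\gamma},
\]
where $a$ ranges over constant transverse vectors and $c>0$ is small and fixed.

\subsection{Linear analysis}

\begin{proposition}\label{pr:inv}
The linearization $(V,\dot\lambda)\mapsto(F,(k_y))$ of (\ref{eq:sys}) at $(0,\lambda^0)$ is an isomorphism, and
\[
\|V\|_*+\sup_y|\dot\lambda_y|\leq C\tau^{-2\kappa}\big(\|\rho F\|_{0,\gamma}+\sup_y|k_y|\big).
\]
\end{proposition}
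\begin{pf}
We have
\[
F=\cJ(V\cdot\nu)+V^\top\!\cdot\nabla e-\sum_y\dot\lambda_y\cdot\nabla b_y ,
\]
where $\cJ$, the linearization in the normal direction, is elliptic. So the index is $0$ and it is enough to prove the estimate. Suppose that, along a sequence with $\tau\to0$, its left hand side is $1$ while $\tau^{-2\kappa}(\|\rho F\|_{0,\gamma}+\sup|k_y|)\to0$.

For a constant transverse vector $a$, we have $Db_y(a)=0$ and $\rho\,D\cH(a)=O(\tau|a|)$, because only the metric $g$ changes under this translation. The optimal vectors in the definition of $\|V\|_*$ satisfy $\tau|a|\leq2\tau^\kappa\,(\tau^\alpha\sup|V|)$, and $\tau^\kappa\leq C\rho^{-\kappa}$. We apply Schauder's estimates at scale $\rho$ to $(V-a)\cdot\nu$, taking $a=0$ where $\rho$ is comparable to $1/\tau$. The term containing $e$ is negligible by (\ref{eq:err}). Since $V-a=\Pi((V-a)\cdot\nu)$, we find that the third term of $\|V\|_*$ is bounded by a constant times the sum of the first two and of $\sup|\dot\lambda_y|$, up to a quantity which tends to $0$.

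Hence, along a subsequence, one of the quantities
\[
|\dot\lambda_y|,\qquad r^{-\alpha}\inf_a\sup_{S_0\cap B(y,r)}|V-a|,\qquad\tau^\alpha\sup|V|
\]
is bounded away from $0$, for some choice of $y$ and $r$. We put $r=\ell_*$ for the first one and $r=1/\tau$ for the last one. Observe also that, in local coordinates, $|V(p)-V(p')|\leq C(1+\dist(p,p'))^\alpha$.

\medskip

\noindent{\em Case 1~: $r$ is bounded.} We subtract from $V$ the optimal vector on $B(y,r)$. In the limit we obtain a field $V_\infty$ on a flat model, whose normal part satisfies the assumptions of Proposition~\ref{pr:liou}. The bound on its symmetric part follows from the second term of the norm, since $a\cdot\nu$ has no symmetric part. So the limit multipliers vanish and $V_\infty\cdot\nu=a\cdot\nu$. Then $V_\infty=\Pi(a\cdot\nu)=a$, which is a contradiction.

\medskip

In the remaining cases $r\to\infty$, and we need the limit equation across $\Gamma$. Let $V'$ be a vector field on $M$, supported in a ball of radius $Cr$, which is transverse near $\Gamma$ and satisfies $|V'|+r|\nabla V'|\leq C$. Differentiating the first variation formula gives
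\[
D^2\mathcal A_{\lambda^0}(V,V')=\int F\,V'\!\cdot\nu+\sum_y\dot\lambda_y\cdot Db_y(V')+O\Big(\int|e|\,(|\nabla V|+\tau|V|)\,|V'|\Big).
\]
By translation invariance, $Db_y(V')$ and $D^2b_y(V,V')$ are $O(1/r)$. There are $O(r^d)$ necks in the support of $V'$. Since $r\leq1/\tau$, we obtain
\begin{equation}\label{eq:weak}
r^{\kappa-d}\,\big|D^2{\rm Area}_g(V,V')\big|\leq Cr^\kappa\big(\tau^{2\kappa}\log r+r^{-1}+\tau^{1-\kappa}\big)\longrightarrow0 .
\end{equation}
The left hand side is the second variation for the rescaled field $r^{-\alpha}V(r\,\cdot)$. The integrand of $D^2{\rm Area}_g(V,V')$ is bilinear in $(\tau V,\nabla V)$ and $(\tau V',\nabla V')$, with bounded coefficients, and $|\nabla V|+\tau|V|\leq C\rho^{-\kappa}$. So we can pass to the limit by dominated convergence. The limit fields below are continuous, and their gradient is $O(|x|^{-\kappa})$. They are therefore in $H^1_{\rm loc}$ on each sheet.

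\medskip

\noindent{\em Case 2~: $r\to\infty$ and $\tau r\to0$.} With $a$ optimal on $B(y,r)$, the fields $r^{-\alpha}(V-a)(r\,\cdot)$ converge locally uniformly to a field $V_\infty$ of growth $\alpha$. It is defined on the union of two hyperplanes $H_1$ and $H_2$, with normals $\nu_1$ and $\nu_2$. The terms containing $\tau V$ or $\tau V'$ disappear, and (\ref{eq:weak}) becomes
\[
\sum_{i=1,2}\int_{H_i}\nabla(V_\infty\cdot\nu_i)\cdot\nabla(V'\cdot\nu_i)=0 .
\]
We take $V'$ to be a test function times a transverse vector tangent to $H_2$. This shows that $V_\infty\cdot\nu_1$ is harmonic on the whole of $H_1$, hence constant. The same holds on $H_2$. So there is a transverse vector $a'$ with $V_\infty\cdot\nu=a'\cdot\nu$ on both hyperplanes. The relation $V=\Pi(V\cdot\nu)$ passes to the limit away from $\Gamma$, and it gives $V_\infty=a'$. This is a contradiction.

\medskip

\noindent{\em Case 3~: $\tau r$ is bounded away from $0$.} In the original metric, $\tau^\alpha V$ converges to a nonzero field $V_\infty$ along $\Sigma$. Since $\Sigma$ is minimal, (\ref{eq:weak}) says that its index form vanishes on the normal parts of $V_\infty$ and $V'$. Every smooth normal field of the immersion $\Sigma$ is the normal part of some $V'$, as one sees using the fields $\del_x\pm t\del_z$. So the normal part of $V_\infty$ is a Jacobi field, and it vanishes. As before this gives $V_\infty=0$, a contradiction.
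\end{pf}

\subsection{The nonlinear problem}

\begin{proposition}\label{pr:red}
For each configuration $Y$, the system (\ref{eq:sys}) has a solution with
\[
\|V\|_*+\sup_y|\lambda_y-\lambda^0_y|\leq C\tau^{1-3\kappa}.
\]
The hypersurface $S(Y):=S_V$ is smooth and embedded. Its area $E(Y)$ is a $C^1$ function of the points of $Y$, and $S(Y)$ is minimal if $Y$ is a critical point of $E$. Moreover,
\begin{equation}\label{eq:E}
|\nabla_y(E-E_0)|\leq C\tau^{1-3\kappa}\quad\mbox{for all }y\in Y,\qquad\operatorname{osc}_Y(E-E_0)\leq C\tau^{1-6\kappa-d}.
\end{equation}
\end{proposition}
\begin{pf}
The mean curvature of $S_V$ is affine in $\nabla^2V$, with coefficients which are smooth functions of $(\tau V,\nabla V)$. The terms which do not contain $\nabla^2V$ carry a factor $\tau$ or the second fundamental form of $S_0$, and both are $O(1/\rho)$. The terms coming from $b_y$ depend smoothly on $V$ modulo transverse constants, on one neck. Hence, in the norms of Proposition~\ref{pr:inv}, the second derivatives of (\ref{eq:sys}) are uniformly bounded near $(0,\lambda^0)$. The error is $O(\tau^{1-\kappa})$, the inverse is $O(\tau^{-2\kappa})$, and $5\kappa<1$. So the contraction principle gives the solution, which is smooth by ellipticity.

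In local coordinates we have $|V(p)-V(p')|\leq C\|V\|_*\dist(p,p')$, where $\dist$ is the ambient distance. If $\dist(p,p')$ is small compared to $\rho(p)$, the two points lie in the same graphical disc of $S_0$ and we use the bound on $\nabla V$. Otherwise we use the first two terms of the norm. So $S(Y)$ is embedded.

The fixed point depends continuously on $Y$, and the linearization of (\ref{eq:sys}) at this point is onto. At a solution, the linearization involves only the normal part of the variation. So the linearized system for normal variations of $S(Y)$ is onto, and hence invertible. By the implicit function theorem, $S(Y)$ depends smoothly on $Y$. Differentiating the constraints, we find
\[
\nabla_yE=\Big(\int_{S_y}\Psi(\nu_z)\,dA\ {\rm Id}+O(\tau)\Big)\lambda_y .
\]
Thus all multipliers vanish at a critical point. The same formula holds for $E_0$, with $S_{\rm mod}(Y)$ and $\lambda^0$. This gives the first estimate in (\ref{eq:E}).

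Both $S_0$ and $S_V$ satisfy the constraints, so the difference of their areas is the difference of the values of $\mathcal A_\lambda$. For $s\in[0,1]$ we have $|\cH(sV,\lambda)|\leq C\tau^{1-3\kappa}/\rho$. We also have $|V|\leq C\tau^{-2\kappa}$ and $\int_{S_0}\rho^{-1}\leq C\tau^{-d}|\log\tau|$. So this difference is $O(\tau^{1-6\kappa-d})$.

It remains to compare the area of $S_0$ with $E_0(Y)$. The region $|x|\leq\ell_*$ contributes an error $O(\tau^{1-d})$. On the wings we expand both integrands about $\psi=0$. The constant terms do not depend on $Y$. The graph of $t|x|$ is critical for both functionals, so the linear terms reduce to boundary integrals. Those on $|x|=\ell_*$ agree up to $O(\tau^{1-d})$, and the one on $|x|=X$, where $\psi=1$, does not depend on $Y$. The remainders differ by $O(\tau/\rho)$ for $|x|\leq X/4$ and are $O(X^{-2})$ beyond. Their total contribution is $O(\tau^{1-\kappa-d})$.
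\end{pf}

\section{The position of the necks}

Fix a maximal family of disjoint closed $\hat d$-balls $D_i\subset\Gamma$ of radius $R$. We call a set $Y$ {\em admissible} if it meets every $D_i$ and if its points are at mutual $\hat d$-distance at least $\delta$. Admissible sets are configurations. A point $y\in Y$ is {\em removable} if $Y\setminus\{y\}$ is still admissible.

A point which is not removable is the only point of $Y$ in some $D_i$. So there are at most $C_n$ such points in a $\hat d$-ball of radius $2R$. If $R$ is large, there are at most $\mu(\Omega)/8$ of them in $\Omega$, where $\Omega$ is either $\Gamma$ or a ball of radius $r_*$.

The number of balls $D_i$ is at most $C_nR^{-d}N$. A maximal $\delta$-separated set containing their centers has at least $c_n\delta^{-d}N$ points. Hence, for $\delta$ small and $R$ large, there exist admissible sets with exactly $N$ points. They form a compact set, and {\em we choose $Y$ which maximizes $E$ among them}. We write $u:=u_Y$. We will show that no constraint is active at $Y$.

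\head{Step 1} {\em Every ball $\Omega\subset\Gamma$ of radius $r_*$ contains between $\mu(\Omega)/4$ and $4\mu(\Omega)$ points of $Y$.}

Suppose that this fails for $\Omega$. Let $Y'$ be any admissible set obtained from $Y$ by moving at most $\mu(\Omega)/4$ points. We apply Lemma~\ref{le:fine}(iii) to $Y'$, in $\Omega$ and in $\Gamma$.

If $\Omega$ contains too few points, there is $y'\in Y'\cap\Omega$ with $u_{Y'}(y')^d\geq2-o(1)$, and there is a removable $y\in Y'$ with $u_{Y'}(y)^d\leq\frac87+o(1)$. If $\Omega$ contains too many points, there is a removable $y\in Y'\cap\Omega$ with $u_{Y'}(y)^d\leq\frac13+o(1)$, and there is $y'\in Y'$ with $u_{Y'}(y')^d\geq1-o(1)$.

In both cases, let $Z:=Y'\setminus\{y\}$. By Lemma~\ref{le:fine}(ii), $u_Z=u_{Y'}+o(1)$. Lemma~\ref{le:dip} provides a point $p$ such that $Z\cup\{p\}$ is admissible and $u_Z(p)\geq u_Z(y')$. By Lemma~\ref{le:fine}(ii) again,
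\[
E_0(Z\cup\{p\})-E_0(Y')=\tfrac2nq_0\big(u_Z(p)^n-u_Z(y)^n\big)+o(1)\geq c_n .
\]
We can repeat this move $\lfloor\mu(\Omega)/4\rfloor$ times, starting from $Y$. This increases $E_0$ by an amount at least of order $r_*^d=\tau^{4\kappa d-d}$. Since $4\kappa d<1-6\kappa$, the second estimate in (\ref{eq:E}) shows that $E$ has increased. This is a contradiction.

\head{Step 2} {\em We have $u\leq3$ on $\Gamma$, and every removable point $y$ satisfies}
\begin{equation}\label{eq:rem}
\hat d(y,Y\setminus\{y\})>2\delta,\qquad u(y)\geq\sup_{\Gamma\cap B(y,2r_*)}u-C_\delta\,m .
\end{equation}

Let $Z:=Y\setminus\{y\}$. Suppose that $p\in\Gamma$ is within distance $3r_*$ of $y$ and that $\hat d(p,Z)\geq\delta$. The $\hat d$-balls of radius $\delta/3$ centered on $Z$ are disjoint, and $d\geq2$. So we can join $y$ to $p$ by a path of length $O(r_*)$ which avoids these balls. Moving $y$ along this path gives a path of configurations. By the first estimate in (\ref{eq:E}), $E-E_0$ changes along it by $O(\tau^\kappa)$, which is $o(m)$. Since $Y$ is a maximizer and $\Phi_\ell'\geq C^{-1}$, Lemma~\ref{le:fine}(ii) yields
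\begin{equation}\label{eq:opt}
u_Z(p)\leq u_Z(y)+o(m).
\end{equation}
Together with Lemma~\ref{le:dip}, this gives
\begin{equation}\label{eq:opt2}
u_Z\leq\max\big(\tfrac14,\ u_Z(y)+o(m)\big)\qquad\mbox{on }\Gamma\cap B(y,2r_*).
\end{equation}

By Step 1 and Lemma~\ref{le:fine}(iii), this ball contains a point where $u^d\geq\frac14-o(1)$. As $d\geq2$, it follows that $u_Z(y)\geq\frac13$. If we had $\hat d(y,Z)\leq2\delta$, then Lemma~\ref{le:dip}, applied to $Z$ at the point $y$, would contradict (\ref{eq:opt}). This proves the first inequality in (\ref{eq:rem}).

By Step 1, every ball $\Omega$ of radius $r_*$ contains at least $\mu(\Omega)/8$ removable points. At one of them $u^d\leq8+o(1)$, and (\ref{eq:opt2}) gives $u\leq3$ on $\Omega$. Lemma~\ref{le:fine}(ii) now shows that $|u-u_Z|\leq C_\delta m$, and the second inequality in (\ref{eq:rem}) follows from (\ref{eq:opt2}). Note that $C_\delta$ does not depend on $R$.

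\head{Step 3} {\em If $R$ is large enough, depending on $n$ and $\delta$, the interior of each $D_i$ contains at least two points of $Y$.}

Suppose that this fails for arbitrarily large $N$. We pass to a flat model, with the origin at the center of the offending ball. Its configuration splits as $Y_1\cup Y_2$, where $Y_1$ consists of the limits of removable points. We set
\[
h_+:=\sup_{\{x=0\}}u\leq3,\qquad h_-:=\inf_{\R^n}(u-t|x|),\qquad\Theta:=(h_+-h_-)/m .
\]
We have $0\leq q_yG_y\leq C_\delta m$ for all $y$. The ball of center $0$ and radius $R\ell/2$ meets at most one $B_y$. By Lemma~\ref{le:fine}(i) and the mean value formula, $h_+\geq u(0)\geq h_-+c_nRm-C_\delta m$. That is,
\begin{equation}\label{eq:gap}
\Theta\geq c_nR-C_\delta .
\end{equation}

Next, let $y\in Y_1$. The ball of center $y$ and radius $\delta\ell/2$ meets no other $B_{y'}$. On this ball, $u+q_yG_y$ is harmonic up to $o(m)$. It is at most $h_++C_\delta m$ by (\ref{eq:PL}), and its value at $y$ is at least $h_+-C_\delta m$ by (\ref{eq:rem}). Harnack's inequality gives
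\begin{equation}\label{eq:har}
u\geq h_+-C_\delta m\qquad\mbox{on }B_y,\quad\mbox{for all }y\in Y_1 .
\end{equation}

By (PL), there is a point $p_0$ with $|x|\leq\ell$ and $u(p_0)\leq h_-+C_nm$. Let $B'$ be the ball of radius $R\ell$ centered at the projection of $p_0$ on $\{x=0\}$. Let $H$ be the harmonic function in $B'$ with boundary values $\min(t|x|,\Theta m)$. Then
\[
H\leq\Theta m,\qquad H(p_0)\geq c_n\min(R,\Theta)\,m .
\]
Let $\tilde u:=u+\sum q_yG_y$, where the sum is over the points $y\in Y_2$ for which $B_y$ meets $B'$. There are at most $C_n$ of them, so $u\leq\tilde u\leq u+C_\delta m$. By Lemma~\ref{le:fine}(i), $\tilde u$ is harmonic up to $o(m)$ in $B'\setminus\bigcup_{y\in Y_1}B_y$. The inequality
\[
\tilde u\geq h_-+H-C_\delta m
\]
holds on $\del B'$ by the definition of $h_-$, and on the balls $B_y$ with $y\in Y_1$ by (\ref{eq:har}). By the maximum principle it holds in $B'$, with a larger $C_\delta$. Evaluating at $p_0$, we get $\min(R,\Theta)\leq C_\delta$. This contradicts (\ref{eq:gap}) when $R$ is large.

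\head{Proof of Theorem~\ref{th:1} when there is no Jacobi field} By Step 3, every point of $Y$ is removable. By Step 2, the points are at mutual $\hat d$-distance $>2\delta$. So all sets close to $Y$ are admissible, and $Y$ is a critical point of $E$. By Proposition~\ref{pr:red}, $\Sigma_N:=S(Y)$ is a smooth embedded minimal hypersurface.

In the original metric, $V$ and $\nabla V$ tend uniformly to $0$, and $\tau$ is a constant times $N^{-1/d}$. Properties (i)--(iii) therefore follow from the corresponding properties of $S_0$. The constants $\delta$, $R$, $\Lambda$ and $K$ depend only on $n$, and we have only required finitely many quantities $o(1)$ to be smaller than constants depending on $n$. Hence $\theta_n$ depends only on $n$. \hfill$\Box$

\section{Killing fields and hyperplanar ends}

The absence of Jacobi fields was used only in Case 3 of the proof of Proposition~\ref{pr:inv}. The two extensions below do not affect \S3, \S4 or \S6.

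\head{End of the proof of Theorem~\ref{th:1}} Let $\mathcal K_i$ be Killing fields whose normal parts form a basis of the Jacobi fields of $\Sigma$. Choose smooth functions $\xi_i$ on $M$, with compact support disjoint from $\Gamma$, which vanish on $\Sigma$ and satisfy $\int_\Sigma d\xi_i(\mathcal K_j)=\delta_{ij}$. We put $\hat b_i(S):=\int_S\xi_i$. Both integrals are computed in the original metric. We add to (\ref{eq:sys}) the constraints $\hat b_i=0$, which hold for $S_0$. In $\mathcal A_\lambda$ we replace the area by $\int(1-\sum\hat\lambda_i\xi_i)\,dA$, where the $\hat\lambda_i$ are new unknowns.

In Proposition~\ref{pr:inv}, we add $\tau^{-\kappa}|\hat\lambda|$ to the norm of the unknowns and $|D\hat b(V)|$ to the norm of the data. In its proof, $\tau^{-\kappa}|\hat\lambda|$ is treated like $\tau^\alpha\sup|V|$. The new terms are supported away from $\Gamma$, so Cases 1 and 2 are unchanged. In Case 3 we obtain a nonzero pair $(V_\infty,\hat\lambda_\infty)$ such that
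\[
\cJ_\Sigma V_\infty^\perp=\sum_i\hat\lambda_{\infty,i}\nabla\hat b_i,\qquad D\hat b_i(V_\infty)=0 .
\]
Integration against $\mathcal K_j$ gives $\hat\lambda_\infty=0$. So $V_\infty^\perp$ is a Jacobi field, and it vanishes because of the constraints. Proposition~\ref{pr:red} follows as before.

By \S6 we obtain a hypersurface $S$ for which all the $\lambda_y$ vanish. The first variation of its area along $\mathcal K_j$ is zero, and so $\sum_i\hat\lambda_iD\hat b_i(\mathcal K_j)=0$ for all $j$. The matrix $D\hat b_i(\mathcal K_j)$ is close to the identity. Therefore $\hat\lambda=0$ and $S$ is minimal. \hfill$\Box$

\head{Proof of Theorem~\ref{th:2}} Let $\Sigma$ be the union of $\cC_1$ and of $k-2$ hyperplanes $\{z=z_i\}$, with $z_1<\dots<z_{k-2}<1$. It has simple crossings along $k-2$ spheres, and $\theta\leq\theta_n$ if $z_1$ is close to $1$. Its Jacobi fields which tend to $0$ at infinity are the normal parts of the horizontal translations.

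Fix $\beta\in(\frac{n-2}2,n-2)$, and let $|p|$ be measured in the original metric. Outside a large ball, $S_0=\Sigma$ and $V$ is normal. There we replace the norms of $V$ and $F$ by the scale invariant norms
\[
\tau^\alpha\big\||p|^\beta V\big\|_{2,\gamma}\qquad\mbox{and}\qquad\tau^{-1}\big\||p|^{\beta+2}F\big\|_{0,\gamma}.
\]
Since $0<\beta<n-2$, the Laplacian of an asymptotically flat manifold is an isomorphism between such spaces, and the linearized system still has index $0$. On the ends, $|p|^{-\beta}$ is a barrier for the Jacobi operator. So the new part of the norm of $V$ is controlled by the data and by the supremum of $\tau^\alpha|V|$ on a set which is compact in the original metric. The limit in Case 3 tends to $0$ at infinity, and it is excluded as above, the $\mathcal K_i$ being the horizontal translations. Thus Proposition~\ref{pr:inv} holds.

On the ends we replace the area by the integral of the difference between the area elements of $S_V$ and of $\Sigma$. This difference is $O(|p|^{-2\beta-2})$, which is integrable because $2\beta>n-2$. For the same reason, no boundary term at infinity appears when we differentiate this renormalized area, or when we test the equation with a horizontal translation. So Proposition~\ref{pr:red}, \S6 and the preceding argument apply. They give a properly embedded minimal hypersurface $\Sigma_N$. Its ends are decaying graphs over $k$ distinct parallel hyperplanes, and hence its total curvature is finite.

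Finally, $\Sigma^\#$ is the disjoint union of $\R\times S^{n-1}$ and of $k-2$ copies of $\R^n$. The hypersurface $\Sigma_N$ is connected, and it is orientable because it is properly embedded in $\R^{n+1}$. It is therefore the connected sum of $N-k+2$ copies of $S^1\times S^{n-1}$, with $k$ points removed. \hfill$\Box$

\end{document}
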